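\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\title{A realization theorem for Iwasawa modules in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}}

\begin{document}
\maketitle

\section{Introduction}

The purpose of this paper is to construct $\ZZ_p^d$-extensions of number fields with a prescribed Iwasawa module. We show that, for odd $p$, every module of finite exponent which can be defined by polynomials occurs, in suitable coordinates on the Iwasawa algebra.

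Fix an odd prime $p$ and an integer $d\geqslant1$. For a number field $F$ let $A(F)$ be the $p$-part of its class group. For an infinite algebraic extension $F_\infty$ of $\QQ$ let $X(F_\infty)$ be the Galois group of its maximal unramified abelian pro-$p$-extension. Let $G\cong\ZZ_p^d$, with basis $\gamma_1,\dots,\gamma_d$, and put
$$
\Lambda=\ZZ_p[[G]],\qquad \fa_n=(\gamma_1^{p^n}-1,\dots,\gamma_d^{p^n}-1)\subset\Lambda .
$$
If $K$ is a number field and $K_\infty/K$ has Galois group $G$, then $X(K_\infty)$ is a finitely generated torsion $\Lambda$-module. The inverse problem asks which modules arise in this way. A closely related question is which sequences $(e_n)$ arise, where $K_n$ is the fixed field of $G^{p^n}$ and $\#A(K_n)=p^{e_n}$.

\medskip\noindent\textbf{Examples} (a) Let $d=1$. Iwasawa \cite{Iw} obtained arbitrarily large $\mu$-invariants by applying genus theory to primes which split completely in the tower; see \cite{HM} for non-commutative towers. Ozaki \cite{Oz1} showed that every finite $\Lambda$-module and every $\mu$-invariant occurs. For prescribed $\lambda$-invariants see \cite{FOO}.

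(b) Let $d\geqslant2$. By Cuoco and Monsky \cite{CM} and Monsky \cite{Mo3},
\begin{equation}\label{monsky}
e_n=(m_0p^n+l_0n+\alpha)p^{(d-1)n}+O(np^{(d-2)n})
\end{equation}
with integers $m_0,l_0$ and a real number $\alpha$. Greenberg conjectured that $e_n$ is a polynomial in $p^n$ and $n$ for large $n$, and Wan \cite{Wa} proved this for function fields of characteristic $p$. A module-theoretic analogue of the conjecture fails (\cite{CM} \S7). To draw arithmetic conclusions from such modules one has to know that they occur.

\medskip\noindent For a module $M$ over the polynomial ring $\ZZ_p[T]=\ZZ_p[T_1,\dots,T_d]$ and a tuple $t=(t_1,\dots,t_d)$ in $\Lambda$, put
$$
M_t=\Lambda\otimes_{\ZZ_p[T]}M,\qquad\text{where }T_i\mapsto t_i .
$$
If $t_i\equiv\gamma_i-1 \bmod \fa_1$, then $\Lambda=\ZZ_p[[t_1,\dots,t_d]]$, and for finitely generated $M$ the module $M_t$ is the completion of $M$ at the origin. We prove the following.

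\head{Theorem 1} \emph{Let $M$ be a finitely generated $\ZZ_p[T_1,\dots,T_d]$-module which is killed by a power of $p$, and let $N\geqslant1$. Then there are a number field $K$, an extension $K_\infty/K$ with Galois group $G$, and elements $t_i\equiv\gamma_i-1\bmod\fa_N$ of $\Lambda$, with the following properties.}

\noindent(a) \emph{There is an isomorphism of $\Lambda$-modules $X(K_\infty)\cong M_t$.}

\noindent(b) \emph{$K_\infty$ is linearly disjoint from the cyclotomic $\ZZ_p$-extension $K^{cyc}$ of $K$. For $\tilde K=K_\infty K^{cyc}$ one has $X(\tilde K)\cong M_t$ as well, with trivial action of $\Gal(\tilde K/K_\infty)$.}

\noindent(c) \emph{For every finite extension $F/K$ in $\tilde K$ one has $A(F)\cong(M_t)_{\Gal(\tilde K/F)}$. In particular, $A(K_n)\cong M_t/\fa_nM_t$ for all $n\geqslant0$.}

\medskip\noindent The prime $2$, modules of infinite exponent, and modules which have no polynomial presentation in any coordinates are not treated here.

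The use of completely split primes and genus theory goes back to \cite{Iw}. Choosing the ramified primes by Chebotarev's theorem, and using free summands of unit groups to keep the class group under control, are ideas of Ozaki \cite{Oz1}, \cite{Oz2}; see also \cite{HMR}. But Chebotarev's theorem prescribes a presentation matrix only modulo an open ideal, and this does not determine the module. For instance, $\FF_p[[T_1,T_2]]/(T_1^2)$ cannot be told apart in this way from $\FF_p[[T_1,T_2]]/(T_1^2+T_2^n)$ for large $n$. We therefore ramify at selected members of a few Galois orbits of primes. Conjugate primes give matrix entries which are exactly equal, and the selection is made in such a way that all errors amount to a change of coordinates.

\section{Some consequences}

We begin with some applications; the construction itself is carried out in the next section. For finite modules the change of coordinates has no effect, so that Ozaki's theorem extends to any number of variables.

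\head{Corollary 2} \emph{Every finite $\Lambda$-module is the Iwasawa module of a $\ZZ_p^d$-extension.}

\head{Proof} Let $\mathfrak m$ be the maximal ideal of $\Lambda$, let $\mathfrak m^NM=0$, and let $T_i$ act on $M$ as $\gamma_i-1$. Since $\fa_N\subset\mathfrak m^N$, the automorphism $\gamma_i-1\mapsto t_i$ of $\Lambda$ is the identity modulo $\mathfrak m^N$. Hence $M_t\cong M$.

\bigskip\noindent The module $X(\tilde K)$ in Theorem 1 is killed by a power of $p$ and by $\gamma-1$, where $\gamma$ generates $\Gal(\tilde K/K_\infty)$. So it is pseudo-null. Thus pseudo-null Iwasawa modules satisfy a form of Murphy's law, in the sense of \cite{Va}.

\head{Corollary 3} \emph{Let $\mathcal O$ be the completion of a finitely generated commutative $\ZZ/p^s$-algebra at a maximal ideal with residue field $\FF_p$. Then there is a multiple $\ZZ_p$-extension $\tilde K/K$ containing $K^{cyc}$ such that $X(\tilde K)$ is cyclic and pseudo-null, and such that there is a ring isomorphism}
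$$
\ZZ_p[[\Gal(\tilde K/K)]]/\operatorname{Ann}X(\tilde K)\cong\mathcal O .
$$

\head{Proof} Choose generators $T_1,\dots,T_d$ of the algebra in the given maximal ideal, and let $M$ be the algebra itself.

\bigskip\noindent For an ideal $I$ in a commutative $\FF_p$-algebra let $I^{[p^n]}$ be the ideal generated by the $p^n$-th powers of its elements. The Hilbert-Kunz function of a module $M$ with respect to $I$ is $n\mapsto\dim_{\FF_p}M/I^{[p^n]}M$. Monsky used these functions to estimate the $p$-ranks of the groups $A(K_n)$, see \cite{Mo1}, \cite{Mo2}. We obtain a converse.

\head{Corollary 4} \emph{Let $I$ be an ideal of finite index in a finitely generated commutative $\FF_p$-algebra $\mathcal R$, and let $M$ be a finitely generated $\mathcal R$-module. Then for some $d$ there is a $\ZZ_p^d$-extension with}
$$
e_n=\dim_{\FF_p}M/I^{[p^n]}M\qquad\text{\emph{for all }}n\geqslant0 .
$$
\emph{One can take any $d$ such that $I=(f_1,\dots,f_d)$ with $\mathcal R$ finite over $\FF_p[f_1,\dots,f_d]$. The same sequence occurs in a $\ZZ_p^{d+1}$-extension containing the cyclotomic $\ZZ_p$-extension.}

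\head{Proof} Such $f_i$ exist: to any generators of $I$ add, for each algebra generator of $\mathcal R$, a monic polynomial in that generator which lies in $I$. Let $T_i$ act as $f_i$. Modulo $p$ one has $\fa_n=\mathfrak m^{[p^n]}=(t_1^{p^n},\dots,t_d^{p^n})$. So $M_t/\fa_nM_t\cong M/I^{[p^n]}M$, and Theorem 1 (c) gives both claims.

\medskip\noindent\textbf{Examples} (a) Let $a=p^2+1$, $M=\FF_p[x,y]/(x^a-y^a)$ and $I=(x,y)$. Write $p^n=ha+b$ with $0\leqslant b<a$. The monomials $x^{i+a\nu}y^j$ with $0\leqslant i,j<a$ form a basis of $M$, and those outside $I^{[p^n]}$ are the ones with $\nu<h$, or with $\nu=h$ and $i,j<b$. So $e_n=ha^2+b^2$, and there is a $\ZZ_p^2$-extension with
$$
e_n=(p^2+1)p^n-\begin{cases}p^2& n\text{ even},\\ p^3-p^2+p& n\text{ odd}.\end{cases}
$$
This is not eventually a polynomial in $p^n$ and $n$.

(b) The Hilbert-Kunz function of the Fermat quartic surface over $\FF_5$, computed by Han and Monsky \cite{HaM}, gives a $\ZZ_5^4$-extension with
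$$
e_n=\tfrac{168}{61}\,5^{3n}-\tfrac{107}{61}\,3^n .
$$

(c) Caminata (\cite{Ca} Theorem B (b)) gives a three-dimensional graded $\FF_5$-algebra with an ideal of finite index, generated by four forms, whose Hilbert-Kunz multiplicity is $80+\frac{17}{36}\sqrt{17}$. Hence this number is the constant $\alpha$ in (\ref{monsky}) for some $\ZZ_5^4$-extension.

\section{Proof of the Main Theorem}

Theorem 1 will follow from a realization theorem for cokernels of a special shape. Fix $q=p^s$ with $s\geqslant1$, and put $R=\ZZ/q$ and $\Omega=R[[G]]$. We write $\fa_N$ also for its image in $\Omega$. Elements of the group ring of a finite group are regarded as functions on the group.

\head{Definition 5} \emph{Let $L$ be a finite free $R$-module, let $B$ be a finite abelian $p$-group, and let $\Delta=R\times L\times B$. For $l\in L$ let $C_l\subset\Delta$ be the subgroup generated by $(1,l,0)$. Let $\iota$ be the involution of $G\times\Delta$, and of $\Omega[\Delta]$, which fixes $R\times L$ and inverts $G\times B$. A pattern on $\Delta$ consists of subsets $\Delta_1,\Delta_2\subset\Delta$ and an element $\theta=\iota\theta$ of $\Omega[\Delta]$, such that}
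$$
\mathcal F=\{f\in R[\Delta]\ :\ f|_{\Delta_1}=0,\ f\text{ \emph{maps to} }0\text{ \emph{in} }R[\Delta/C_l]\text{ \emph{for all} }l\in L\}
$$
\emph{is a free $R$-module. For $x\in\Omega[\Delta]$ we then put}
$$
M(x)=\coker\big(\Omega\otimes_R\mathcal F\rightarrow\Omega^{\Delta_2},\ f\mapsto(xf)|_{\Delta_2}\big).
$$

\head{Lemma 6} \emph{For every finitely generated $R[T_1,\dots,T_d]$-module $M$ there is a pattern with the following property. If $N\geqslant1$ and $x\equiv\theta\bmod\fa_N$, then $M(x)\cong M_t$ for some $t$ with $t_i\equiv\gamma_i-1\bmod\fa_N$.}

\head{Proof} We first apply Higman's linearization trick. Present $M$ by generators $m_j$ and relations of degree at most $h$. Take symbols $[T^\nu m_j]$, $|\nu|\leqslant h$, as new generators, and add the relations $T_i[T^\nu m_j]=[T_iT^\nu m_j]$ for $|\nu|<h$. The old relations now have constant coefficients. Thus $M$ is the cokernel of
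$$
A_0+T_1A_1+\dots+T_dA_d:\ V\otimes_RR[T]\rightarrow W\otimes_RR[T]
$$
for finite free $R$-modules $V,W$ and $R$-linear maps $A_j:V\to W$.

Let $Q=Q_0\oplus\dots\oplus Q_d$, with $Q_0=W$ and $Q_i=V$ for $i\geqslant1$, and let $L=\Hom(Q,R)$. Define split injections $\beta_j:V\to Q$ by
$$
\beta_0v=(A_0v,-v,\dots,-v),\qquad \beta_jv=(A_jv,0,\dots,v,\dots,0)\quad(1\leqslant j\leqslant d),
$$
where the last $v$ is placed in $Q_j$. Let $L_j\subset L$ be the annihilator of $\beta_jV$. Let $B$ be the $\FF_p$-vector space with basis $a_j,b_j,b_j'$ $(0\leqslant j\leqslant d)$. Let $\Delta_1$ consist of
\begin{itemize}
\item all $(z,l,b)$ with $z\notin\{-1,0,1\}$ or $b\notin\{b_0,\dots,b_d,b_0',\dots,b_d'\}$,
\item the elements $(-1,0,b_j)$, and $(1,l,b_j)$ for $l\in L_j$,
\item the elements $(-1,l,b_j')$ for $l\in L$.
\end{itemize}
A function $f$ vanishing on $\Delta_1$ lies in $\mathcal F$ if and only if, for every $b$, the functions $f_z=f(z,\cdot\,,b)$ satisfy
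$$
f_{-1}(y-l)+f_0(y)+f_1(y+l)=0\qquad(y,l\in L).
$$
This is Pexider's equation. As $2$ is invertible, it implies that $f_1(u)+f_{-1}(u')$ depends only on $u+u'$. Therefore $\varphi=f_1-f_1(0)$ is additive and equals $f_{-1}-f_{-1}(0)$, and the solutions are
$$
f_1=\varphi+\alpha,\qquad f_{-1}=\varphi+\alpha',\qquad f_0=-2\varphi-\alpha-\alpha',
$$
with $\varphi\in\Hom(L,R)=Q$ and $\alpha,\alpha'\in R$. For $b=b_j$ the vanishing on $\Delta_1$ means $\alpha=\alpha'=0$ and $\varphi\in\beta_jV$. For $b=b_j'$ it means $\varphi=0$ and $\alpha'=0$. Hence $\mathcal F\cong V^{d+1}\oplus R^{d+1}$ is free, the element $(v_j,\alpha_j)_j$ corresponding to
$$
f(z,l,b_j)=\kappa(z)\,l(\beta_jv_j),\qquad f(z,l,b_j')=\kappa'(z)\,\alpha_j .
$$
Here $\kappa$ and $\kappa'$ take the values $1,-2,1$ and $0,-1,1$ at $z=-1,0,1$, and vanish elsewhere.

Let $\Delta_2$ consist of the $(0,l,a_i)$, $0\leqslant i\leqslant d$, where $l$ is $0$ or runs through a basis of $\Hom(Q_i,R)\subset L$. Put
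$$
\theta_b=\begin{cases}1&\text{for }b=a_0-b_i,\ a_i-b_i,\ a_i-b_i'\quad(0\leqslant i\leqslant d),\\ \gamma_i-1&\text{for }b=a_i-b_0\quad(1\leqslant i\leqslant d).\end{cases}
$$
None of these $b$ is the negative of another. Put $\theta_{-b}=\iota\theta_b$ for them, and $\theta_b=0$ in all remaining cases. Then $\theta=\sum_b\theta_b\,[(-1,0,b)]$ is fixed by $\iota$, and we have a pattern.

Now let $x\equiv\theta\bmod\fa_N$. Both
$$
\xi(b)=\sum_{z,y}\kappa(z)\,x(-z,y,b)\qquad\text{and}\qquad\xi'(b)=\sum_{z,y}\kappa'(z)\,x(-z,y,b)
$$
are congruent to $\theta_b$ modulo $\fa_N$. From $(xf)(0,l,a)=\sum_{z,y,b}x(-z,y,a-b)f(z,l-y,b)$ we get
\begin{align*}
(xf)(0,0,a_i)&=\sum_j\xi'(a_i-b_j')\,\alpha_j+(\text{terms in the }v_j),\\
(xf)(0,l,a_i)-(xf)(0,0,a_i)&=\sum_j\xi(a_i-b_j)\,l(\beta_jv_j).
\end{align*}
The matrix $(\xi'(a_i-b_j'))$ is congruent to the identity, hence invertible. So the first set of coordinates cancels against the $\alpha_j$, and $M(x)$ is the cokernel of the map $\Omega\otimes V^{d+1}\to\Omega\otimes Q$ with components
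$$
\sum_{j=0}^d\xi(a_0-b_j)A_jv_j\qquad\text{and}\qquad\xi(a_i-b_i)v_i-\xi(a_i-b_0)v_0\quad(1\leqslant i\leqslant d).
$$
The $\xi(a_i-b_i)$ are units for $0\leqslant i\leqslant d$. Eliminating $v_1,\dots,v_d$, we are left with the cokernel of $A_0+\sum t_iA_i$, where
$$
t_i=\frac{\xi(a_0-b_i)\,\xi(a_i-b_0)}{\xi(a_0-b_0)\,\xi(a_i-b_i)}\equiv\gamma_i-1\mod\fa_N .
$$
It remains to lift the $t_i$ to $\Lambda$, keeping this congruence.

\head{Theorem 7} \emph{Let a pattern and an integer $N\geqslant1$ be given, and let $\Gamma\cong\ZZ_p$. Then there are a number field $K$, an extension $\tilde K/K$ with Galois group $\Gamma\times G$, and an element $x\equiv\theta\bmod\fa_N$ of $\Omega[\Delta]$, such that the following holds.}

\noindent(a) \emph{The fixed field of $G$ is $K^{cyc}$. There is only one prime of $K$ above $p$, and it is totally ramified in $\tilde K$.}

\noindent(b) \emph{$\Gamma$ acts trivially on $X(\tilde K)$, and $X(\tilde K)\cong M(x)$ as $\Lambda$-modules.}

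\bigskip\noindent Let us first deduce Theorem 1. Choose $q$ with $qM=0$, take the pattern of Lemma 6, and let $K_\infty$ be the fixed field of $\Gamma$. This gives part (b) of Theorem 1. Let $\mathcal L$ be the maximal unramified abelian pro-$p$-extension of $\tilde K$. It is unramified over $K$ outside $p$. For $K\subset F\subset\tilde K$ the group $\Gal(\mathcal L/F)$ is the semidirect product of $X(\tilde K)$ with an inertia group at the unique prime above $p$. Dividing by this inertia group and by the commutators gives $A(F)=X(\tilde K)_{\Gal(\tilde K/F)}$. This is (c), and (a) follows by passing to the limit.

For Theorem 7 we need three lemmas. The first provides a base field which is $p$-rational in the sense of \cite{MN}. We fix an embedding $\overline\QQ\subset\mathbb C$ and denote complex conjugation by $c$.

\head{Lemma 8} \emph{For every $n$ there is a totally imaginary Galois number field $k$, with maximal real subfield $k^+$ and maximal $p$-ramified pro-$p$-extension $\cM$, such that $k^+(\mu_q)=k^+(\mu_p)$ and the following holds for all finite extensions $E/k$ in $\cM$.}

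\noindent(a) \emph{$E$ has only one prime $\fp$ above $p$, and $\fp$ is totally ramified in $\cM$. Moreover, $A(E)=0$ and $[E(\mu_p):E]=p-1$.}

\noindent(b) \emph{$\Gal(\cM/E)^{ab}\cong\ZZ_p^{r_2(E)+1}$, and $\mathcal O_E^\times\otimes\ZZ_p$ embeds as a direct summand into the group $U^1_\fp$ of principal units of $E_\fp$.}

\noindent(c) \emph{Both eigenspaces of $c$ on $\Gal(\cM/k)^{ab}$, and the $c$-invariants of $\mathcal O_k[1/p]^\times\otimes\ZZ_p$, have rank at least $n$.}

\head{Proof} Let $k_0=\QQ(\sqrt{-1})$ if $p\equiv3\bmod4$, and $k_0=\QQ(\sqrt{-p})$ otherwise. This field has one prime above $p$, its completion there does not contain $\mu_p$, its class number is less than $p$, and $k_0\not\subset\QQ(\mu_p)$. Let $\cM$ be its maximal $p$-ramified pro-$p$-extension. By class field theory $\Gal(\cM/k_0)^{ab}\cong\ZZ_p^2$, and this group equals its inertia subgroup. Hence $\cM/k_0$ is totally ramified at $p$. Since $\Gal(\cM/k_0)$ has Euler characteristic $-r_2(k_0)=-1$ (\cite{NSW} X \S7), it is a free pro-$p$-group of rank $2$.

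Let $E/k_0$ be finite in $\cM$. The Hilbert $p$-class field of $E$ lies in $\cM$, so it equals $E$. As $[E:\QQ]$ is twice a power of $p$, the only quadratic subfield of $E$ is $k_0$, and $E\cap\QQ(\mu_p)=\QQ$. This gives (a). By Schreier's formula $\Gal(\cM/E)$ is free of rank $r_2(E)+1$. Its abelianization is the cokernel of $\mathcal O_E^\times\otimes\ZZ_p\to U_\fp^1$, a map of free $\ZZ_p$-modules of ranks $r_2(E)-1$ and $2r_2(E)$. This gives (b).

Let $k$ be the compositum of the layer of degree $p^{s-1}$ of the cyclotomic $\ZZ_p$-extension of $k_0$ and a high layer of the anticyclotomic one. Then $\Gal(k/\QQ)$ is the product of $\ZZ/p^{s-1}$ and a dihedral group. So $k^+$ has exactly $p^{s-1}$ real places, and $r_2(k^+)$ is as large as we wish. By Dirichlet's theorem and (b), the plus part of $\Gal(\cM/k)^{ab}$ has rank $r_2(k^+)+1$, and the other two ranks in (c) are $r_1(k^+)+r_2(k^+)$.

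\bigskip\noindent Put $m=\#L+2$, and choose $k$ as in Lemma 8 with $n\geqslant2m+1$ large. Then there is an extension $\tilde k/k$ in $\cM$, Galois over $k^+$, with
$$
\cG=\Gal(\tilde k/k)=\Gamma\times G\times\Delta,
$$
such that the fixed field of $G\times\Delta$ is $k^{cyc}$, and such that $c$ acts on $\cG$ as $\iota$, extended by the identity on $\Gamma$. From now on $E$ denotes a finite extension of $k$ in $\tilde k$. Put
$$
r=r_2(k),\qquad U_E=\mathcal O_E[1/p]^\times\otimes R,\qquad U=\varprojlim_EU_E,
$$
the limit being taken via the norms. Since $\tilde k/k$ is totally ramified at $\fp$, the normalized valuations at $\fp$ are compatible with the norms. They define a map $\val:U\to R$ which is invariant under $\cG$ and $c$.

\head{Lemma 9} \emph{$U$ is free of rank $r$ over $R[[\cG]]$, and $U_E=U_{\Gal(\tilde k/E)}$ for all $E$. There is a basis $e_0,\dots,e_{r-1}$ of $U$ such that $ce_j=\pm e_j$ for all $j$, $ce_0=e_0$, $\val(e_j)=1$ for $m<j\leqslant2m$, and $\val(e_j)=0$ for the other $j$.}

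\head{Proof} Let $G_S(E)$ be the Galois group of the maximal extension of $E$ unramified outside $p$. It has cohomological $p$-dimension at most $2$. By Lemma 8 (a), both the Picard group and the Brauer group of $\mathcal O_E[1/p]$ have trivial $p$-part, and $\mu_p\not\subset E$. So $H^j(G_S(E),\mu_q)$ is $U_E$ for $j=1$ and is zero otherwise. Let $Y$ be the Pontrjagin dual of $H^1(G_S(\tilde k),\mu_q)$. The Hochschild-Serre spectral sequence shows that $Y_{\Gal(\tilde k/E)}=U_E^\vee$ and $H_1(\cG,Y)=0$. As $U_k\cong R^r$, Nakayama's lemma implies that $Y$ is free of rank $r$ over $R[[\cG]]$. Jannsen's spectral sequence (\cite{Ja} Cor. 13)
$$
\Ext^i_{R[[\cG]]}\big(H^j(G_S(\tilde k),\mu_q)^\vee,R[[\cG]]\big)\Rightarrow\varprojlim_EH^{i+j}(G_S(E),\mu_q)
$$
now gives $U\cong\Hom_{R[[\cG]]}(Y,R[[\cG]])$. This is the limit of the isomorphisms
$$
U_E\cong\Hom_{R[[\cG]]}(Y,R[\Gal(E/k)]),\qquad u\mapsto\Big(y\mapsto\sum_gy(g^{-1}u)\,g\Big),
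$$
which proves the first assertion. Lift a basis of $c$-eigenvectors of $U_k$ to eigenvectors in $U$ by means of $(1\pm c)/2$. At least $2m+1$ of them are fixed by $c$. The map $\val$ is surjective and vanishes on the others, so an $R$-linear change among the fixed vectors gives the required values.

\bigskip\noindent Fix a generator $\zeta$ of $\mu_q$. Let $v\nmid p$ be a prime of $k$ of norm $\equiv1\bmod q$, together with an extension to $\overline\QQ$, again denoted by $v$. For a $v$-unit $u\in E^\times$ define $[u,v]_E\in R$ by
$$
u^{(\mathrm N-1)/q}\equiv\zeta^{[u,v]_E}\mod v,
$$
where $\mathrm N$ is the norm of $v|_E$. With $P=\Gal(E/k)$ and its decomposition group $P_v$, put
$$
\rho_v(u)=\sum_{g\in P/P_v}[g^{-1}u,v]_E\;g\ \in R[P/P_v].
$$
Writing $\FF_w$ for the residue field at a prime $w$ of $E$, this identifies $\bigoplus_{w\mid v}\FF_w^\times\otimes R$ with $R[P/P_v]$ as a $P$-module, and the norms correspond to the natural projections. In the limit we get an $R[[\cG]]$-linear map $\rho_v:U\to R[[\cG/\cG_v]]$.

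If $v$ is inert in $k/k^+$, then its Frobenius element in $\cG$ has the form $(hc)^2=h\,\iota(h)$ with $h\in\cG$. So in this case
\begin{equation}\label{plus}
\cG_v\subset\Gamma\times R\times L .
\end{equation}

\head{Lemma 10} \emph{Let $E$ be stable under $c$, and let $g\in P=\Gal(E/k)$ be fixed by $\iota$. Let $V\subset E^\times\otimes R$ be a $c$-stable free $R[P]$-submodule of finite rank. Let $\rho:V\to R[P/\langle g\rangle]$ be an $R[P]$-linear map with $\rho(cu)=\varepsilon\,\iota\rho(u)$ for all $u$, where $\varepsilon=\pm1$. Then there are infinitely many $v$ as above such that the Frobenius element of $v$ in $\Gal(E/k^+)$ is $g^{1/2}c$, and such that $\rho_v=\rho$ on $V$. In particular, $v$ is inert in $k/k^+$, and its Frobenius element in $P$ is $g$.}

\head{Proof} By Lemma 8 we have $\Gal(E(\mu_q)/k^+)=\Gal(E/k^+)\times\mu_{p-1}$, where $\mu_{p-1}\subset R^\times$. The field $E'=E(\mu_q,V^{1/q})$ is Galois over $k^+$. As $[E(\mu_q):E]$ is prime to $p$, Kummer theory gives an exact sequence of $p$-groups
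$$
1\rightarrow V^*\rightarrow\Gal(E'/k(\mu_q))\rightarrow P\rightarrow1,\qquad V^*=\Hom(V,\mu_q).
$$
Lift $(c,\varepsilon)$ to an element $\tilde c$ of order $2$ in $\Gal(E'/k^+)$. Since $p$ is odd, the sequence stays exact on the fixed points of $\tilde c$. So $g$ has a lift $h$ commuting with $\tilde c$. If $f$ is the order of $g$, then $h^f\in V^*$ is fixed by $g$ and $\tilde c$.

Define $\lambda\in V^*$ by $\lambda(u)=\zeta^{a}$, where $a$ is the coefficient of $1$ in $\rho(u)$. The assumptions on $\rho$ show that $\lambda$ is fixed by $g$ and $\tilde c$, too. Since $V^*$ is free over $R[P]$, we can write, additively,
$$
\lambda-h^f=(1+g+\dots+g^{f-1})\,\eta,\qquad\eta\in V^*.
$$
After averaging we may assume that $\eta$ is fixed by $\tilde c$. Replacing $h$ by $\eta h$, we then have $h^f=\lambda$.

By Chebotarev's theorem there are infinitely many $v$ with Frobenius element $h^{1/2}\tilde c$ in $\Gal(E'/k^+)$. Their Frobenius element over $k$ is $h$. It fixes $\mu_q$, so the norm of $v$ is $\equiv1\bmod q$. Their Frobenius element over $E$ is $\lambda$, which means $\zeta^{[u,v]_E}=\lambda(u)$ for $u\in V$. Hence $\rho_v(u)$ and $\rho(u)$ have the same coefficient of $1$ for all $u$, and $\rho_v=\rho$ by linearity.

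\head{Proof of Theorem 7} Put $H=\Gamma\times G$, and let $k'$ be its fixed field, so that $\Gal(k'/k)=\Delta$. The field $K$ will be an abelian extension of $k'$.

\medskip\noindent\emph{Step 1: The primes.} Let $E_0$ be the fixed field of $\Gamma^p\times G^{p^N}$, and let $P=\Gal(E_0/k)$. By Lemma 10, applied to $U_{E_0}$ and $g=1$, there are distinct primes $u_1,\dots,u_{r-1}$ with Frobenius element $c$ in $\Gal(E_0/k^+)$ and
\begin{equation}\label{u}
\rho_{u_j}(e_i)=\delta_{ij}\quad\text{in }R[P]\qquad(0\leqslant i<r).
\end{equation}
Let $V$ be the group of elements of $E_0^\times$ which are units outside the primes above $p,u_1,\dots,u_{r-1}$, tensored with $R$. Since $A(E_0)=0$, the valuations give an exact sequence
$$
0\rightarrow U_{E_0}\rightarrow V\rightarrow R[P]^{r-1}\rightarrow0 .
$$
The prime $u_j|_{E_0}$ is fixed by $c$, so the corresponding basis vector has a $c$-invariant lift $\pi_j\in V$. The $e_i$ and the $\pi_j$ form an $R[P]$-basis of $V$.

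Let $\gamma$ be a generator of $\Gamma$. Put $g_1=g_2=\gamma$, and let $g_3,\dots,g_m$ be the elements $(1,l,0)$, $l\in L$. Put $x_2=\theta$, and $x_i=1$ for $i\neq2$. By Lemma 10 with $\varepsilon=1$ there are further distinct primes $v_1,\dots,v_m$, inert in $k/k^+$, such that $v_i$ has Frobenius element $g_i$ in $P$, and such that in $R[P/\langle g_i\rangle]$
\begin{equation}\label{v}
\rho_{v_i}(e_0)=x_i,\qquad\rho_{v_i}(\pi_i)=\rho_{v_i}(\pi_{m+i})=1,\qquad\rho_{v_i}=0\text{ on the other basis vectors.}
\end{equation}

Let $\Sigma_0$ be the set of all primes of $k'$ above $u_1,\dots,u_{r-1}$. For $i=1,2$ let $\Sigma_i$ be the set of the primes $\delta v_i$ of $k'$ with $\delta\in\Delta_i$. In Step 2 we choose a set $\Sigma_3$ of primes of $k'$ above $v_3,\dots,v_m$, and we let $\Sigma$ be the union of these four sets. As an $H$-module, $R[[\cG/\cG_v]]$ is the sum of the $R[[H/H_w]]$ for the primes $w\mid v$ of $k'$. So the maps $\rho_v$ define an $R[[H]]$-module
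$$
\mathcal C=\coker\Big(U\rightarrow\bigoplus_{w\in\Sigma}R[[H/H_w]]\Big).
$$

\medskip\noindent\emph{Step 2: The module $\mathcal C$.} We first take $\Gamma$-coinvariants. By (\ref{plus}), the target of $\rho_v$ then becomes $\Omega[\Delta]$ for $v=u_j,v_1,v_2$, and $\Omega[\Delta/C_l]$ for $v=v_i$ with $g_i=(1,l,0)$. By (\ref{u}) and (\ref{v}) the matrix of
$$
(\rho_{v_1},\rho_{u_1},\dots,\rho_{u_{r-1}}):\ U_\Gamma\rightarrow\Omega[\Delta]^r
$$
is the identity modulo $\fa_N$. So this map is an isomorphism, and the preimage $e$ of $(1,0,\dots,0)$ satisfies $e\equiv e_0\bmod\fa_NU_\Gamma$. Therefore
$$
x:=\rho_{v_2}(e)\equiv\theta\mod\fa_N,
$$
and $\rho_{v_i}(e)$ is a unit for $i\geqslant3$. Moreover, $U_\Gamma$ maps onto the sum of the components at $\Sigma_0\cup\Sigma_1$, with kernel $\Omega^{\Delta\smallsetminus\Delta_1}e$.

Consider the natural map $R^{\Delta\smallsetminus\Delta_1}\to\bigoplus_lR[\Delta/C_l]$. Its kernel $\mathcal F$ is free. Since $R$ is self-injective, its image is free and is a direct summand. The map
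$$
(\rho_{v_3},\dots,\rho_{v_m}):\ \Omega^{\Delta\smallsetminus\Delta_1}e\rightarrow\bigoplus_l\Omega[\Delta/C_l]
$$
arises from it by extending scalars and multiplying by the units $\rho_{v_i}(e)$. So it has kernel $(\Omega\otimes\mathcal F)e$, and its image is a direct summand over $\Omega$. As $\Omega$ is local, this image projects isomorphically onto a suitable set of coordinates. The coordinates are indexed by the primes of $k'$ above $v_3,\dots,v_m$, and we let $\Sigma_3$ be such a set.

Now $U_\Gamma$ maps onto the sum of the components at $\Sigma_0\cup\Sigma_1\cup\Sigma_3$, with kernel $(\Omega\otimes\mathcal F)e$. On this kernel the map to the components at $\Sigma_2$ is $fe\mapsto(xf)|_{\Delta_2}$. Hence $\mathcal C_\Gamma\cong M(x)$. By Nakayama's lemma, $U$ itself maps onto the sum of the components at $\Sigma_0\cup\Sigma_1\cup\Sigma_3$. So $\mathcal C$ is generated by the components at $\Sigma_2$. On these $\Gamma$ acts trivially, because $\cG_{v_2}=\Gamma$. We conclude that
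\begin{equation}\label{C}
\mathcal C=\mathcal C_\Gamma\cong M(x).
\end{equation}

\medskip\noindent\emph{Step 3: The field $K$.} Let $\fp$ be the prime of $k'$ above $p$. Since $A(k')=0$, the maximal abelian pro-$p$-extension of $k'$ unramified outside $\Sigma\cup\{\fp\}$ has the Galois group
$$
\Big(U^1_\fp\times\prod_{w\in\Sigma}\FF_w^\times\otimes\ZZ_p\Big)\Big/\big(\mathcal O_{k'}^\times\otimes\ZZ_p\big).
$$
We define two $R$-valued characters of this group, using the symbols $\FF_w^\times\to R$ given by the maps $\rho_v$.

By Lemma 8 (b) there is a character $\chi_1$ which equals the symbol on $\FF_w^\times$ for every $w\in\Sigma$. We may add to it any character of $\Gal(\cM/k')^{ab}$, which is a free quotient of $U_\fp^1$ of rank greater than $d+1$. In this way we arrange that $\chi_1$ and the reciprocity map to $H$ together give a surjection $U^1_\fp\to R\times H$.

Let $\chi_2$ be the symbol on $\FF_w^\times$ for $w\mid u_j$ with $m<j\leqslant2m$, and zero on all other factors. By (\ref{u}) and Lemma 9, the sum of these symbols is the map $\val$ on $U_{k'}$. So $\chi_2$ vanishes on the global units and is well defined. It is unramified at $\fp$. By the reciprocity law for a $p$-unit of valuation prime to $p$, its value on the Frobenius element at $\fp$ generates $R$.

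Let $K/k'$ be the extension cut out by $(\chi_1,\chi_2)$, and let $\tilde K=K\tilde k$. Then
$$
\Gal(\tilde K/k')=\Phi\times H,\qquad\Phi=R\times R .
$$
The decomposition group at $\fp$ is the whole group, and the inertia group is $(R\times0)\times H$. This proves (a). The inertia group at $w\in\Sigma$ is the subgroup of $\Phi$ of order $q$ generated by $(1,1)$ if $w\mid u_j$ with $m<j\leqslant2m$, and by $(1,0)$ otherwise.

\medskip\noindent\emph{Step 4: Genus theory.} Write $X=X(\tilde K)=\Gal(\mathcal L/\tilde K)$ and $\cW=\Gal(\mathcal L/k')$, and let $D\subset\cW$ be a decomposition group at $\fp$. Then $\cW=XD$. The group $D$ is abelian, since locally $\mathcal L$ is the compositum of $\tilde K$ with an unramified extension of $k'_\fp$. Let $I_\Phi$ be the augmentation ideal of $\Phi$. We claim that
\begin{equation}\label{genus}
X/I_\Phi X\cong\mathcal C .
\end{equation}

As $D$ is abelian, the commutator subgroup of $\cW_0=\Gal(\mathcal L/\tilde k)$ is $I_\Phi X$. The group $\cW_0^{ab}$ is generated by inertia groups, because $X(\tilde k)=0$. The inertia groups of $\cW_0$ inject into $\Phi$, so $\cW_0^{ab}$ is killed by $q$. Choose $\varphi\in D\cap\cW_0$ above $(0,1)\in\Phi$. Then $D\cap\cW_0$ is generated by $\varphi$ and by its inertia subgroup, which maps isomorphically onto $R\times0$. So $D\cap X$ is generated by $\varphi^q$, and therefore $D\cap X\subset I_\Phi X$.

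For $E\supset k'$ it follows that $X_{\Gal(\tilde K/E)}$ is the quotient of $\Gal(\mathcal L/E)^{ab}$ by the decomposition group at $\fp$. In other words, it is the Galois group of the maximal abelian extension of $E$ in $\mathcal L$ in which the prime above $p$ splits completely. By Abhyankar's lemma this is the maximal abelian $p$-extension of $E$ which is split above $p$, is unramified outside $\Sigma$, and has ramification indices dividing $q$. Since $A(E)=0$, class field theory gives
\begin{equation}\label{finite}
X_{\Gal(\tilde K/E)}\cong\coker\Big(U_E\rightarrow\bigoplus_{w'\mid\Sigma}\FF_{w'}^\times\otimes R\Big),
\end{equation}
where $w'$ runs through the primes of $E$ above $\Sigma$. This is compatible with the Galois action and the norms, and in the limit we get (\ref{genus}).

\medskip\noindent\emph{Step 5: $\Phi$ acts trivially on $X$.} Let $\mathfrak M$ be the maximal ideal of $\ZZ_p[[\Phi\times H]]$. By (\ref{finite}) for $E=k'$, the module $X$ is finitely generated, and
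$$
\overline X=X/\mathfrak MX=\coker\big(U_{k'}\rightarrow\FF_p^\Sigma\big)
$$
is the quotient of $\cW^{ab}/p$ by $D$. The basis vector $[w]$ of $\FF_p^\Sigma$ generates the inertia group at $w$ in $\overline X$.

Let $w=\delta u_j\in\Sigma_0$. By (\ref{u}) and (\ref{v}), the image of $\delta e_j$ in $\FF_p^\Sigma$ is $[w]$. So $[w]=0$ in $\overline X$. Suppose that $j=i$ or $j=m+i$, with $1\leqslant i\leqslant m$. The element $\delta N_{E_0/k'}\pi_j$ has valuation $1$ at $w$ and valuation $0$ at all other primes not above $p$. By (\ref{v}), its symbol is $1$ at $\delta v_i$ and $0$ at the other primes above $v_1,\dots,v_m$. If $\delta v_i\in\Sigma$, the reciprocity law thus shows that the Frobenius element of $w$ in $\overline X$ is $\pm[\delta v_i]$. Consequently $\overline X$ is generated by the Frobenius elements of the primes above $u_1,\dots,u_m$, and also by those of the primes above $u_{m+1},\dots,u_{2m}$.

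For $w\in\Sigma_0$ choose a decomposition group in $\cW$, and in it a Frobenius lift $\varphi_w$ and a generator $\tau_w$ of the inertia group whose image in $\Phi$ is $(1,0)$ or $(1,1)$. These two elements commute, since $\tau_w^q=1$ and the norm of $w$ is $\equiv1\bmod q$. Write
$$
\tau_w=y_w\sigma_w,\qquad\varphi_w=z_wh_w,\qquad y_w,z_w\in X,\quad\sigma_w,h_w\in D .
$$
Since $D$ is abelian, the commutation relation says that
$$
(\sigma_w-1)z_w=(h_w-1)y_w\quad\text{in }X .
$$
The images of $y_w$ and $z_w$ in $\overline X$ are those of $\tau_w$ and $\varphi_w$. In particular, $y_w\in\mathfrak MX$. By (\ref{plus}), $h_w$ acts on $X$ through an element of $\Phi\times\Gamma$, and this group acts trivially on $X/I_\Phi X$ by (\ref{C}) and (\ref{genus}). Hence
$$
(\sigma_w-1)z_w\in\mathfrak M\,I_\Phi X .
$$
For the $w$ above $u_1,\dots,u_m$, the $z_w$ generate the module $X$ by Nakayama's lemma, and all $\sigma_w$ act as $(1,0)$. For the $w$ above $u_{m+1},\dots,u_{2m}$, the $z_w$ again generate $X$, and all $\sigma_w$ act as $(1,1)$. These two elements generate $\Phi$. Therefore $I_\Phi X\subset\mathfrak M\,I_\Phi X$, and so $I_\Phi X=0$. Together with (\ref{C}) and (\ref{genus}), this proves (b).

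\end{document}
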